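\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Complex H\'enon maps with $J\neq J^\star$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The closure $J^\star$ of the saddle points of a complex H\'enon map is contained in the Julia set $J=J^+\cap J^-$. Guerini and Peters, and then Dujardin, proved equality under hyperbolicity assumptions on $J^\star$, and it has been an open problem whether any assumption is needed. We show that $J$ can be strictly larger than $J^\star$. For each nonzero Jacobian of modulus different from $1$, this happens for a locally dense set of maps of every sufficiently large degree.

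In the dissipative examples a relatively open piece of $J^-$ lies in $J^+$ and stays away from all periodic points. We use chains of near tangencies, as Berger and Biebler did for wandering domains. The chains are tuned so that the rescaled returns follow a prescribed sequence of volume preserving quadratic H\'enon maps.
\end{abstract}

\section{Introduction}

The Julia set of a polynomial in one variable is at once the set where the iterates fail to be normal, the support of the measure of maximal entropy, and the closure of the repelling cycles. For a complex H\'enon map these descriptions produce two sets. Write $K^+$ and $K^-$ for the sets of points with bounded forward, respectively backward, orbit, and let $J^\pm=\partial K^\pm$. Non-normality in both time directions defines $J=J^+\cap J^-$. The support $J^\star$ of the measure of maximal entropy is the closure of the saddle periodic points \cite{BLS}, and is contained in $J$. It is a long-standing question whether $J=J^\star$ for every H\'enon map, see \cite{GP,D}.

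Equality is known under several forms of hyperbolicity. Bedford and Smillie \cite{BS} proved it when $J$ is a hyperbolic set. Following an approach of Forn\ae ss \cite{F}, Guerini and Peters \cite{GP} proved it for maps that are hyperbolic on $J^\star$ and \emph{substantially dissipative}, meaning that $|\mathrm{Jac}(f)|<\deg(f)^{-2}$. For such Jacobians they could weaken hyperbolicity to quasi-hyperbolicity, or to a dominated splitting on $J^\star$; see also \cite{LP}. Dujardin \cite{D} then showed that hyperbolicity on $J^\star$ suffices for every Jacobian. It remained to decide whether this last hypothesis can be removed as well. We prove that it cannot.

\begin{theorem}\label{main}
Let $0<|\delta|<1$ and let $d$ be sufficiently large. There is a nonempty open set $\mathcal O$ of polynomials of degree $d$ such that, for a dense set of $p\in\mathcal O$, the map
\[
f(x,y)=(p(x)-\delta y,\;x)
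\]
has the following property. There is an open ball $B\subset\C^2$ that contains no periodic point and satisfies
\[
\emptyset\neq B\cap J^-\subset J^+ .
\]
In particular $J\neq J^\star$. Moreover $J\setminus J^\star$ contains a disk of the unstable manifold of a saddle fixed point.
\end{theorem}

The inverse of $f$ is conjugate to a map of the same form with Jacobian $1/\delta$, and has the same sets $J$ and $J^\star$. This gives the following.

\begin{corollary}
For every $\delta\in\C^*$ with $|\delta|\ne1$ there is a H\'enon map with Jacobian $\delta$ whose Julia set $J$ is not contained in the closure of the periodic points.
\end{corollary}

The degree $d$ depends on $\delta$ and is large. We do not know whether there are substantially dissipative examples, or examples with $|\delta|=1$.

The closest earlier construction is that of wandering Fatou components by Berger and Biebler \cite{BB}, which builds on a scenario of Colli and Vargas \cite{CV}. From \cite{BB} we take the chain of near tangencies with geometrically growing return times, the implicit description of long orbit segments, and the use of finitely many parameters in rotation. In \cite{BB} the rescaled returns degenerate to one-dimensional maps. The new point here is to choose the return times so that the rescaled returns preserve volume, and to prescribe them freely.

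Compositions of these returns can keep a compact piece of $K^-$ bounded while expelling a given nearby point outside $K^-$. Doing this for countably many points, we obtain a piece of $K^-$ that lies in $K^+$, but along which the iterates are nowhere equicontinuous. The idea that returns near tangencies can imitate arbitrary area preserving maps is due to Gonchenko, Turaev and Shilnikov \cite{T,GTS}. Expelling points by automorphisms is a standard device of Anders\'en--Lempert theory \cite{A,FR}. All of these tools are proved below in the form in which we use them.

Section \ref{sec:folds} introduces the family of maps and shows that it has many near tangencies. In section \ref{sec:renorm} we select parameters with prescribed returns, and in section \ref{sec:quad} we study compositions of these returns. Theorem \ref{main} is proved in section \ref{sec:proof}.

\section{H\'enon maps with folds}\label{sec:folds}

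\noindent{\bf H\'enon maps.} Fix $\delta$ with $0<|\delta|<1$. The orbits $(x_n,x_{n-1})$ of $f$ are the solutions of
\begin{equation}\label{rec}
x_{n+1}+\delta x_{n-1}=p(x_n).
\end{equation}
We use the maximum norm on $\C^k$ and write $\D$ for the unit disk. We need three standard facts \cite{FM,BS}.
\begin{itemize}
\item The iterates $f^{\pm n}$, $n\geq0$, are uniformly bounded on compact subsets of $K^\pm$.
\item The set $K^-$ has empty interior, so $J^-=K^-$.
\item In a continuous family $f_t$ of constant degree, the set $\{(t,z):z\in K^-(f_t)\}$ is closed.
\end{itemize}

\noindent{\bf The model.} Choose an integer $l$ with $|\delta|^{-l}\geq 2\cdot10^4$ and put
\[
q=|\delta|^{l+1},\qquad h=q/100,\qquad \lambda=|\delta|q^{-2}/2,\qquad \Lambda=2q^{-2}.
\]
Then $\lambda h\geq100$. To each point of $\frac h2\mathbb Z[i]$ of modulus less than $0.3$ we attach a \emph{linear symbol} $s$, and we call this point $o_s$. The symbol has a slope
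\[
\lambda_s\in\{2q^{-2},\ q^{-2}/2,\ 2|\delta|q^{-2},\ |\delta|q^{-2}/2\}\subset[\lambda,\Lambda],
\]
where the four slopes are assigned to the four classes modulo $h\mathbb Z[i]$, and the class of $0$ receives $\lambda$. Thus every point of $\overline D(0,1/4)$ is within $h$ of a center $o_s$ of each slope. The symbols with centers $0$ and $h$ are named $\mathtt 0$ and $\mathtt 1$. Let $D_s=D(o_s,3/\lambda_s)$. The disks $\overline D(o_s,4/\lambda_s)$ are disjoint and lie in $D(0,1/3)$, and on them we define
\[
P(x)=\lambda_s(x-o_s).
\]

Define $\tau$ and $\theta$, and then choose an integer $N$, such that
\begin{equation}\label{constants}
\tau=\frac{(\Lambda+2)^{-l}}{24},\qquad
\left(\frac{|\delta|}{(\Lambda+2)^{3}}\right)^{10\theta}=|\delta|,\qquad
2^{-\theta(1+\theta)^{N-1}}\leq|\delta| .
\end{equation}
We add $N$ \emph{fold symbols} $F_i$, indexed by $i\in\mathbb Z/N$. Each has a disk $D_{F_i}=D(o_{F_i},\varrho)$, chosen so that the closed disks of radius $2\varrho$ are disjoint and lie in $\{1/3<|x|<1/2\}$. On these larger disks let
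\[
P(x)=\kappa(x-o_{F_i})^2+2\delta x/\mu,
\]
where $\kappa=10/\varrho$ and $\mu$ is the larger root of $\mu+\delta/\mu=\lambda$.

\begin{lemma}\label{family}
For every $\eta\in(0,1)$ and every sufficiently large $d$ there is a nonempty open set $\mathcal O$ of polynomials of degree $d$ with the following property. Each $p$ in a dense subset of $\mathcal O$ belongs to a family $p_t=p+\sum_i t_ie_i$, $t\in\C^N$, $\deg e_i<d$, such that:
\begin{itemize}
\item[(i)] for $\|t\|\leq2\tau$, the function $p_t-P$ on each linear disk $\overline{D_s}$, and the function $p_t-P-t_i$ on $\overline{D_{F_i}}$, are bounded by $\eta$ together with their first two derivatives;
\item[(ii)] for $s=\mathtt0,\mathtt1$ the map $f_t$ associated with $p_t$ has a saddle fixed point $(\xi_s,\xi_s)$ with $\xi_s\in D_s$, and neither $\xi_s$ nor the expanding multiplier $\mu_s$ depends on $t$;
\item[(iii)] the numbers $\gamma_s=\delta\mu_s^{-3}$, $s=\mathtt0,\mathtt1$, generate a dense subgroup of $\C^*$.
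\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathcal O$ consist of the polynomials of degree $d$ that are sufficiently close to $P$ on the larger closed disks. By Runge's theorem it is nonempty for all large $d$. By Rouch\'e's theorem, $p(\xi)=(1+\delta)\xi$ has a unique solution $\xi_s\in D_s$. It is close to the corresponding solution for $P$, and $\mu_s+\delta/\mu_s=p'(\xi_s)$.

Take $e_i=(x-\xi_{\mathtt0})^2(x-\xi_{\mathtt1})^2\tilde e_i$. Here $\tilde e_i$ is chosen once, by Runge's theorem and using the fixed points of $P$, so that $e_i$ is close to $1$ on the larger disk of $F_i$ and to $0$ on the other larger disks. This gives (i) and (ii).

The derivatives $p'(\xi_{\mathtt0})$ and $p'(\xi_{\mathtt1})$ can be varied freely without moving the fixed points. By Kronecker's theorem a dense set of pairs in $(\C^*)^2$ generate dense subgroups, so (iii) holds for a dense set of $p$.
\end{proof}

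We fix such a family, with $\eta$ small enough for Lemmas \ref{distortion} and \ref{parameter} below. The letter $C$ denotes constants that depend only on the model and the family.

\medskip
\noindent{\bf Itineraries.} Our estimates all derive from the next lemma.

\begin{lemma}\label{local}
Let $\Theta_n:\D^3\times\D^3\to(\frac12\D)^3$ be holomorphic maps, indexed by a finite or infinite interval of integers. Given boundary values in $\D^3$ at the finite ends, the system $\mathbf v_n=\Theta_n(\mathbf v_{n-1},\mathbf v_{n+1})$ has a unique solution. It depends holomorphically on the boundary values and on holomorphic parameters.

If two systems have the same equations at all sites within distance $m$ of $n$, their solutions at $n$ differ by at most $C2^{-m}$. If two systems have the same boundary values and their maps differ by at most $\eps$, their solutions differ by at most $C\eps$.
\end{lemma}

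\begin{proof}
By the Schwarz--Pick lemma each $\Theta_n$ contracts the Kobayashi distance by a factor $1/2$, and $(\frac12\D)^3$ has finite diameter in $\D^3$. The contraction principle gives the solution and the last estimate. The other estimate follows by applying the contraction $m$ times.
\end{proof}

By Rouch\'e's theorem, $p_t$ has an inverse branch $\varphi_s:2\D\to D_s$ for each linear symbol, and $p_t'$ has an inverse branch $\psi_s:2\D\to D_s$ for each fold symbol. Given a sequence of symbols, we consider the unknowns $\mathbf v_n=(x_n,r_n^+,r_n^-)$ and the equations
\begin{equation}\label{system}
\begin{aligned}
&x_n=\varphi_s(x_{n+1}+\delta x_{n-1}), && r_n^\pm=\frac1{p_t'(x_n)-\delta r^\pm_{n\pm1}} &&\text{at a linear symbol } s,\\
&x_n=\psi_s(\delta r^+_{n+1}+\delta r^-_{n-1}), && r_n^\pm=0&&\text{at a fold symbol } s.
\end{aligned}
\end{equation}
Lemma \ref{local} applies to this system. At linear sites
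\begin{equation}\label{rbound}
(\Lambda+2)^{-1}\leq|r_n^\pm|\leq(\lambda-2)^{-1}\leq|\delta| .
\end{equation}

A \emph{word} is a finite or one-sided infinite sequence of linear symbols. For a word $w=s_1\dots s_n$, solve \eqref{system} with boundary values $(u,0,0)$ at site $0$ and $(v,0,0)$ at site $n+1$, where $u,v\in\D$. This gives the only solution of \eqref{rec} at the sites $1,\dots,n$ with $x_0=u$, $x_{n+1}=v$ and $x_k\in D_{s_k}$. Put
\[
X_w(u,v)=x_1,\qquad Y_w(u,v)=x_n,\qquad A_w(u,v)=\prod_{k=1}^nr_k^- .
\]
The linearization of \eqref{rec} is a tridiagonal system with determinant $1/\prod r_k^-=1/\prod r_k^+$. Cramer's rule gives
\begin{equation}\label{deriv}
\partial_uX_w=\delta r_1^+,\qquad \partial_vY_w=r_n^-,\qquad \partial_vX_w=A_w,\qquad \partial_uY_w=\delta^nA_w .
\end{equation}
For infinite words only one of $X_w(u)$ and $Y_w(v)$ is defined, and the first two formulas persist by passing to the limit.

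\begin{lemma}\label{distortion}
If $\eta$ is small enough, then for every finite word $w$ the ratio of any two values of $A_w$ on $\D^2$ is within $h/2$ of $1$. Moreover, writing $\alpha(w)=A_w(0,0)$, the numbers $\lambda_s|\alpha(ws)/\alpha(w)|$ and $\lambda_s|\alpha(sw)/\alpha(w)|$ lie in $[0.9,1.1]$ for each linear symbol $s$.
\end{lemma}

\begin{proof}
For the model $P$ the numbers $r_k^-$ do not depend on $(u,v)$. Lemma \ref{local} therefore bounds the oscillation of $r_k^-$ on $\D^2$ both by $C\eta$ and by $C2^{-\min(k,n+1-k)}$, where $C$ depends only on the model. By \eqref{rbound}, the oscillation of $\log A_w$ is at most $C\sum_{k\geq0}\min(\eta,2^{-k})$, which tends to $0$ with $\eta$.

For the second claim, $\alpha(ws)$ is a value of $A_w$ multiplied by the factor $r^-$ at the new site. Similarly $\alpha(sw)$ is a value of $A_w$ multiplied by the factor $r^+$ at the new site. In both cases $|\lambda_sr^\pm-1|\leq2/\lambda$.
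\end{proof}

\begin{definition}
An \emph{itinerary} is a two-sided sequence of symbols without adjacent folds. Its \emph{critical sequence} $(x_n^*)$ is the first component of the solution of \eqref{system}. The \emph{defect} at a fold site $n$ is
\[
E=x^*_{n+1}+\delta x^*_{n-1}-p_t(x^*_n).
\]
\end{definition}

Consider a fold with the maximal word $w$ on its left and $w'$ on its right. Let
\begin{equation}\label{psi}
\Psi(u,z,v)=X_{w'}(z,v)+\delta Y_w(u,z)-p_t(z),
\end{equation}
omitting $u$ or $v$ if the corresponding word is infinite. Orbit segments that follow $w$ and $w'$, and take the values $u,z,v$ at the three consecutive folds, join to form an orbit exactly when $\Psi(u,z,v)=0$.

At the values of the critical sequence we have $\Psi=E$, and $\partial_z\Psi=0$ by \eqref{system} and \eqref{deriv}. We call $Q=-\frac12\partial_z^2\Psi$, evaluated there, the \emph{curvature} of the fold. Cauchy's estimates give $|Q-\kappa|\leq5$, and show that $E$, $Q$ and the $r_n^\pm$ are uniformly Lipschitz on $\|t\|\le\tau$. By Lemma \ref{local}, changing the itinerary beyond distance $m$ from the fold changes $E$ by at most $C2^{-m}$. The same holds for $Q$ if the $m$ symbols on either side are linear.

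\begin{lemma}\label{parameter}
If $\eta$ is small enough, then for every itinerary the defect at a fold $F_i$ is such that $E(t)+t_i$ is $\frac12$-Lipschitz on $\|t\|\leq\tau$. For the itinerary $\mathtt0^\infty F_i\mathtt0^\infty$ we have $|E(t)|\leq2\tau$ on this set.
\end{lemma}

\begin{proof}
For $\|t\|\leq2\tau$ the maps in \eqref{system} are within $C\eta$ of those of the model, with $C$ depending only on the model. Hence $E(t)+t_i$ is within $C\eta$ of the defect of the model, and Cauchy's estimates give the first claim.

For $\mathtt0^\infty F_i\mathtt0^\infty$ the critical sequence of the model is $x_n=o_{F_i}(\delta/\mu)^n$, $x_{-n}=o_{F_i}\mu^{-n}$, $n\geq0$. Its defect is zero.
\end{proof}

The last result of this section is a quantitative gap lemma, in the spirit of those of Buzzard \cite{Bu} and Biebler \cite{Bi}.

\begin{proposition}\label{cover}
Let $\|t\|\leq\tau$, $i\in\mathbb Z/N$ and $m\geq l$. There are words $w^-,w^+$ of length $m$ such that, in every itinerary containing $w^-F_iw^+$, the defect at this fold is at most $C2^{-m}$ in modulus.
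\end{proposition}

\begin{proof}
By Lemma \ref{local} it suffices to bound the defect $E$ of $\mathtt0^\infty w^-F_iw^+\mathtt0^\infty$. Put $\alpha^+=\alpha(w^+)$, $\alpha^-=\delta^{|w^-|+1}\alpha(w^-)$ and $b=|\alpha(\mathtt0^l)|\le1$. We construct words of length $l+k$ with
\begin{equation}\label{inv}
\frac13\leq\frac{|\alpha^+|}{bq^{2k}}\leq3,\qquad
\frac13\leq\frac{|\alpha^-|}{bq^{2k+1}}\leq3,\qquad
|E|\leq\frac{bq^{2k}}{12}.
\end{equation}
For $k=0$ take $w^\pm=\mathtt0^l$, and use Lemma \ref{parameter} together with $2\tau\leq b/12$.

Suppose that we replace $w^+$ by $w^+s$. The function $X(z)$ of the right-hand word then changes by $X_{w^+}(z,v')-X_{w^+}(z,v'')$, where $v'\in D_s$ and $v''\in D_{\mathtt0}$. By Lemma \ref{distortion} and $6/\lambda<h/2$, this change lies in the disk $\alpha^+\overline D(o_s,h)$ for all $z\in\D$.

Interpolate linearly between the old and the new function $\Psi(z)$. Each intermediate function has a unique critical point in $D_{F_i}$, namely the fixed point of the contraction $z\mapsto\psi_{F_i}(X'(z)+\delta Y'(z))$. The derivative of the critical value with respect to the interpolation parameter is the change of $X$ at that point. So the change of $E$ also lies in $\alpha^+\overline D(o_s,h)$.

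Choose the slope $2q^{-2}$ if $|\alpha^+|\geq bq^{2k}$, and $q^{-2}/2$ otherwise. Since $|E/\alpha^+|\leq1/4$, some symbol $s$ of that slope has $|o_s+E/\alpha^+|\leq h$. By Lemma \ref{distortion} the first condition in \eqref{inv} now holds for $k+1$. The new defect is at most
\[
2h|\alpha^+|\leq bq^{2k+1}/12 .
\]
Next replace $w^-$ by $sw^-$ in the same way, using $\alpha^-$ and the slopes $2|\delta|q^{-2}$ and $|\delta|q^{-2}/2$. This gives the other two conditions for $k+1$. Since $q<1/2$, the proposition follows.
\end{proof}

\section{Prescribed renormalizations}\label{sec:renorm}

In this section we select parameters for which the rescaled passages from fold to fold are close to prescribed maps
\[
g_{a,c}(Z,Z')=(aZ^2+c-Z',\;Z).
\]

\begin{definition}
A \emph{control} is a sequence $\omega=(a_j,c_j)_{j\geq0}$ of pairs of complex numbers with $2^{-j}\leq|a_j|\leq1$ and $|c_j|\leq1$. Two controls are close if they agree on a long initial segment.
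\end{definition}

We will use itineraries $w_0F_0w_1F_1w_2\dots$, where $w_0$ is infinite to the left and indices of folds are read modulo $N$. The $j$-th fold is at site $T_j$. We write $z_j=x^*_{T_j}$ and $\eps_j=|\delta|^{T_j}$, and let $\Psi_j$ be the function \eqref{psi} at this fold. A quantity is \emph{negligible} if it is bounded by $Ce^{-\beta T_j}$, with constants $C,\beta>0$ that do not depend on $j$, $\omega$ or $T_0$.

\begin{theorem}\label{renorm}
There is $0<\rho\leq1/\Lambda$ such that the following holds for all large $T_0$. To each control $\omega$ we can associate a parameter $t$, an itinerary as above with $w_0$ eventually equal to $\mathtt0$, and numbers $\sigma_j,a_j'\in\C^*$, with these properties.
\begin{itemize}
\item[(i)] $T_j$, $\sigma_j$ and $w_j$ depend only on the entries $0,\dots,j$ of $\omega$. The parameter $t$ and each $x_n^*$ depend continuously on $\omega$, and $t\to0$ uniformly as $T_0\to\infty$.
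\item[(ii)] $(1+\theta)T_{j}\leq T_{j+1}\leq\frac32T_{j}$ and $C^{-1}\leq|\sigma_j|^3/(|a_j|\eps_j)\leq C$. Moreover $|a_j'/a_j-1|\leq1/2$, and $a_j'/a_j\to1$ as $j\to\infty$, uniformly in $\omega$.
\item[(iii)] If $\zeta_i=\sigma_iZ_i$ satisfies $|\zeta_i|\leq\rho$ for $i=j-1,j,j+1$, then
\begin{multline}\label{normal}
\sigma_j\delta^{-T_j}\,\Psi_j(z_{j-1}+\zeta_{j-1},z_j+\zeta_j,z_{j+1}+\zeta_{j+1})\\
=(1+\epsilon_1)Z_{j+1}-(1+\epsilon_2)a_j'Z_j^2-c_j+(1+\epsilon_3)Z_{j-1}+\epsilon_4 .
\end{multline}
Each $|\epsilon_k|$ is at most $1/10$, and at most $C\max_i|\zeta_i|$ plus a negligible term. For $j=0$ the terms with index $j-1$ are absent.
\end{itemize}
\end{theorem}

The coefficients $a_j'$ will be adjusted by means of the following lemma.

\begin{lemma}\label{tune}
For every $\eps>0$ the following holds for all large $m$ and all $\|t\|\le\tau$. Consider an itinerary in which only the exponents $k,k'\geq m$ of one word
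\[
w=w^+\mathtt0^k\mathtt1^{k'}w^-,\qquad |w^\pm|\leq m,
\]
between two consecutive folds are allowed to vary. Put $W(k,k')=\delta^{|w|+1}A^3$, where $A$ is the product of the $r_n^-$ over the sites of $w$. If $0<|W^*|\leq|W(m,m)|/m$, then $|W^*/W(k,k')-1|<\eps$ for some $k,k'\geq m$.
\end{lemma}

\begin{proof}
Think of $w$ as obtained from the word with $k=k'=m$ by inserting symbols in the middle of the two runs. By Lemma \ref{local}, each of the at most $4m$ old factors $r_n^-$ changes by $O(2^{-m/2})$.

For the constant itinerary $s=\mathtt0$ or $s=\mathtt1$ we have $r_n^-=1/\mu_s$. So an inserted factor at distance $e\geq m/2-1$ from the ends of its run equals $1/\mu_s+O(2^{-e})$. Hence, uniformly in $k$ and $k'$,
\[
W(k,k')=W(m,m)\,\gamma_{\mathtt0}^{k-m}\gamma_{\mathtt1}^{k'-m}\bigl(1+O(m2^{-m/2})\bigr).
\]

By Lemma \ref{family}(iii) there is $L$ such that the products $\gamma_{\mathtt0}^n\gamma_{\mathtt1}^{n'}$ with $|n|,|n'|\leq L$ approximate each point of the annulus $\{|\gamma_{\mathtt0}|\leq|z|\leq1\}$ with relative error less than $\eps/2$. Multiply them by $\gamma_{\mathtt0}^{L'}\gamma_{\mathtt1}^L$ with $L'\geq L$. Since $|\gamma_{\mathtt0}|<1$, products with nonnegative exponents approximate every sufficiently small nonzero number to the same accuracy.
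\end{proof}

\begin{proof}[Proof of Theorem \ref{renorm}]
Put $m_0=\lfloor\theta T_0\rfloor$, $m_j=\lfloor\theta T_{j-1}\rfloor$ for $j\geq1$, and $t^{(-1)}=0$. At stage $j$ we construct an itinerary
\[
I_j=w_0F_0w_1\dots w_jF_jw_j^+\mathtt0^\infty,
\]
numbers $\sigma_j$ and $a_j'$, and a parameter $t^{(j)}$. They will satisfy the inequalities in (ii), and the defects of $I_j$ at $t^{(j)}$ will satisfy
\begin{equation}\label{target}
E_i=-c_i\delta^{T_i}/\sigma_i\qquad\text{for all } i\geq0 \text{ with } j-N<i\leq j .
\end{equation}
All choices at stage $j$ are fixed as functions of the entries $0,\dots,j$ of $\omega$.

\smallskip
\emph{Step 1: the next fold.} Apply Proposition \ref{cover} to $t^{(j-1)}$, $F_j$ and $m_j$, and call the resulting words $w_j^\pm$. Let $Q_j^*$ be the curvature of $\mathtt0^\infty w_j^-F_jw_j^+\mathtt0^\infty$ at $t^{(j-1)}$.

\smallskip
\emph{Step 2: the next word.} For $j=0$ let $w_0=\mathtt0^\infty w_0^-$ and $a_0'=a_0$, and choose $\sigma_0$ with $Q_0^*\sigma_0^3=a_0\delta^{T_0}$. For $j\geq1$ let
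\[
w_j=w_{j-1}^+\mathtt0^k\mathtt1^{k'}w_j^-,\qquad k,k'\geq m_j .
\]
Let $A_j^*$ be the product of the $r_n^-$ over $w_j$, computed for $I_j$ at $t^{(j-1)}$, and define
\begin{equation}\label{scales}
\sigma_j=\frac{\delta^{T_{j-1}}}{\sigma_{j-1}A_j^*},\qquad a_j'=Q_j^*\sigma_j^3\delta^{-T_j}.
\end{equation}
Since $T_j-T_{j-1}=|w_j|+1$, in the notation of Lemma \ref{tune} we have
\[
\frac{a_j'}{a_j}=\frac{W^*}{W(k,k')},\qquad\text{where}\quad W^*=\frac{Q_j^*\delta^{2T_{j-1}}}{a_j\sigma_{j-1}^3}.
\]
The induction hypothesis gives $C^{-1}\eps_{j-1}\leq|W^*|\leq C4^j\eps_{j-1}$ and $j=O(\log T_{j-1})$. By \eqref{rbound} and \eqref{constants},
\[
|W(m_j,m_j)|\geq\bigl(|\delta|(\Lambda+2)^{-3}\bigr)^{4m_j+1}\geq C^{-1}\eps_{j-1}^{2/5}.
\]
So Lemma \ref{tune} applies when $T_0$ is large. We choose $k,k'$ such that $|a_j'/a_j-1|$ is at most $1/2$, and is bounded by a function of $m_j$ that tends to $0$.

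The bounds on $\sigma_j$ follow from \eqref{scales}. We have $T_j\geq(1+\theta)T_{j-1}$ because $|w_j|\geq m_j$. By \eqref{rbound},
\[
C^{-1}\eps_{j-1}\leq|W(k,k')|\leq|\delta|^{4|w_j|},
\]
so that $T_j\leq\frac32T_{j-1}$. This proves (ii).

\smallskip
\emph{Step 3: the next parameter.} At $t^{(j-1)}$ the equations \eqref{target} hold for $I_j$ up to errors $C2^{-m_j}$. For $i<j$ this is because they held exactly for $I_{j-1}$, which agrees with $I_j$ up to site $T_{j-1}+m_j$. For $i=j$ it follows from Step 1 and
\[
|\delta^{T_j}/\sigma_j|\leq C2^j\eps_j^{2/3}\leq C\eps_j^{1/10}\leq C2^{-m_j}.
\]
The folds in \eqref{target} have distinct symbols. By Lemma \ref{parameter}, the map that replaces each corresponding coordinate $t_i$ by $t_i+E_i(t)+c_i\delta^{T_i}/\sigma_i$ is a $\frac12$-contraction in these coordinates. Its fixed point $t^{(j)}$ solves \eqref{target}, and
\[
\|t^{(j)}-t^{(j-1)}\|\leq C2^{-m_j}.
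\]
For large $T_0$ the sum of these bounds is as small as we like, so all parameters stay in $\|t\|<\tau$. This completes the induction.

\smallskip
\emph{Step 4: the limit.} Let $t=\lim t^{(j)}$ and $I=\lim I_j$. Then $I$ agrees with $I_j$ up to site $T_j+m_{j+1}$, and $\|t-t^{(j)}\|\leq C2^{-m_{j+1}}$. Together with Lemma \ref{local} this gives (i).

Let $E_j$ and $Q_j$ be the defect and curvature for $(I,t)$, and let $A_j=A_{w_j}(z_{j-1},z_j)$. Comparison with stage $j$ gives
\[
|Q_j/Q_j^*-1|\leq C2^{-m_j},\qquad |A_j/A_j^*-1|\leq CT_j2^{-m_j},
\]
and both bounds are negligible. Comparison with stage $j+N-1$, and the choice of $N$ in \eqref{constants}, give
\[
|E_j+c_j\delta^{T_j}/\sigma_j|\leq C2^{-m_{j+N}}\leq C\eps_j .
\]
Thus $\sigma_j\delta^{-T_j}E_j+c_j=O(\sigma_j)$ is negligible too.

By Lemma \ref{distortion} and Cauchy's estimates, the functions $\log A_w$ are uniformly Lipschitz on $(\frac34\D)^2$. Using \eqref{deriv} and $\partial_z\Psi_j(z_{j-1},z_j,z_{j+1})=0$, the value of $\Psi_j$ in \eqref{normal} is therefore
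\[
A_{j+1}\zeta_{j+1}(1+O(\zeta))+\delta^{T_j-T_{j-1}}A_j\zeta_{j-1}(1+O(\zeta))+E_j-Q_j\zeta_j^2(1+O(\zeta)),
\]
where $\zeta=\max_i|\zeta_i|$. Multiply by $\sigma_j\delta^{-T_j}$. By \eqref{scales}, the leading coefficients of $Z_{j+1}$, $Z_{j-1}$ and $Z_j^2$ become $A_{j+1}/A_{j+1}^*$, $A_j/A_j^*$ and $-a_j'Q_j/Q_j^*$. This proves (iii) for small $\rho$ and large $T_0$.
\end{proof}

\noindent{\bf Captured and lost points.} Fix a large $T_0$, write $f_\omega$ for the map associated with $\omega$, and put $R_j=(1+\theta)^jT_0\leq T_j$. Given $y\in\C^2$, let $(x_n)$ be the orbit of $f_\omega$ with $(x_{T_0},x_{T_0-1})=y$, and define
\[
Z_j=(x_{T_j}-z_j)/\sigma_j,\qquad \Phi_j(y)=(Z_j,Z_{j-1})\quad(j\geq1).
\]

\begin{definition}
The point $y$ is \emph{captured up to $j$} if $|Z_i|<R_i$ for $0\leq i\leq j$, and $x_n$ lies in the disk of its symbol at every linear site between $T_0$ and $T_j$. It is \emph{captured} if this holds for all $j$. It is \emph{lost} if $|x_n-x_n^*|>\rho$ for some $n\geq T_0$.
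\end{definition}

By Theorem \ref{renorm}(i), each $\Phi_j(y)$ is continuous in $(y,\omega)$. Being captured up to $j$ and being lost are open conditions on $(y,\omega)$.

The numbers $\sigma_jR_j$ are negligible, and the solution along a word is uniformly Lipschitz in its boundary values on $(\frac34\D)^2$. So for large $T_0$ every captured point satisfies
\begin{equation}\label{tube}
|x_n-x_n^*|\leq\min(\rho/2,\varrho)\qquad\text{for all }n\geq T_0 .
\end{equation}

\begin{lemma}\label{return}
For $j\geq1$ there are holomorphic maps $\tilde g_j$ and $\chi_j$ from the bidisk $\{\|W\|<R_j\}$ to $\C^2$ with
\[
\|\tilde g_j-g_{a_j',c_j}\|\leq1/R_j
\]
and the following property. If $y$ is captured up to $j$, then
\[
y=\chi_j(\Phi_j(y)),\qquad\Phi_{j+1}(y)=\tilde g_j(\Phi_j(y)),
\]
and $y$ is captured up to $j+1$ provided that $\|\Phi_{j+1}(y)\|<R_{j+1}$.
\end{lemma}

\begin{proof}
Define
\[
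\chi_j(Z,Z')=f_\omega^{T_0-T_j}\bigl(z_j+\sigma_jZ,\;Y_{w_j}(z_{j-1}+\sigma_{j-1}Z',z_j+\sigma_jZ)\bigr).
\]
Let $|Z_j|,|Z_{j-1}|<R_j$. By Rouch\'e's theorem, \eqref{normal} has exactly one zero $Z_{j+1}$ in the disk $|\sigma_{j+1}Z_{j+1}|<\rho$. This zero is holomorphic in $(Z_j,Z_{j-1})$ and is $O(R_j^2)$. All the $\zeta_i$ are then negligible, and hence so is $Z_{j+1}-(a_j'Z_j^2+c_j-Z_{j-1})$.

Put $\tilde g_j(Z_j,Z_{j-1})=(Z_{j+1},Z_j)$. Since $\Psi_j$ vanishes, the orbit of $y$ continues along the word $w_{j+1}$ and arrives at $z_{j+1}+\sigma_{j+1}Z_{j+1}$.
\end{proof}

Let $\iota=g_{0,0}$, an isometry of order four. The next two lemmas describe what happens while the control does little: small points only rotate, but large points are lost.

\begin{lemma}\label{idle}
Suppose that $c_j=0$ for $1\le j_0\leq j<j_1\leq\infty$. Let $M<R_{j_0}$ and
\[
S=\sum_{j_0\leq j<j_1}\bigl(2M^2|a_j|+1/R_j\bigr).
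\]
If $\|W\|+S\leq M$, then for every finite $j\in(j_0,j_1]$ the point $\tilde g_{j-1}\circ\dots\circ\tilde g_{j_0}(W)$ is defined and lies within $S$ of $\iota^{j-j_0}(W)$.
\end{lemma}

\begin{proof}
On $\{\|W\|\leq M\}$ we have $\|\tilde g_j-\iota\|\leq2M^2|a_j|+1/R_j$. Now use induction.
\end{proof}

\begin{lemma}\label{escape}
Suppose that $c_j=0$ and $a_{j+1}=a_j/2$ for all $j\geq j_0\geq1$. If $|Z_{j_0-1}|\leq2|Z_{j_0}|$ and $|a_{j_0}Z_{j_0}|\geq36$, then $y$ is lost.
\end{lemma}

\begin{proof}
Suppose not. At a linear site $|x_n^*-o_s|<2/\lambda_s$, so $\rho\leq1/\Lambda$ gives $x_n\in D_s$. Hence \eqref{normal} vanishes along the orbit for all $j\ge1$.

If $j\geq j_0$, $|Z_{j-1}|\leq2|Z_j|$ and $|a_jZ_j|\geq36$, it follows that
\[
|Z_{j+1}|\geq\tfrac13|a_j||Z_j|^2-|Z_{j-1}|-1\geq\tfrac14|a_j||Z_j|^2 .
\]
Both conditions therefore persist, and $u_j=|a_jZ_j|/8$ satisfies $u_{j+1}\geq u_j^2$. Thus $\log|Z_j|\geq2^{j-j_0}\log4$. On the other hand $|\sigma_jZ_j|\leq\rho$ and Theorem \ref{renorm}(ii) give $\log|Z_j|\leq CT_j\leq CT_0(3/2)^j$, a contradiction.
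\end{proof}

\section{Compositions of quadratic H\'enon maps}\label{sec:quad}

Let $\Gamma$ be the set of finite compositions of maps $g_{a,c}$ with $|a|,|c|\leq1$. The goal of this section is the following statement, whose proof is a variant of the argument of Anders\'en \cite{A} and Forstneri\v c--Rosay \cite{FR}.

\begin{proposition}\label{push}
Let $K\subset\C^2$ be compact, let $y\in\C^2$, and suppose that $\max_K|H|<|H(y)|$ for some polynomial $H$. Then for every $M$ there is $g\in\Gamma$ with $\|g-\mathrm{id}\|<1$ on $K$ and $\|g(y)\|>M$.
\end{proposition}

For a polynomial $H$ let $V_H=(\partial_{Z'}H,-\partial_ZH)$ be its Hamiltonian vector field.

\begin{lemma}\label{flow}
If the flow of $V_H$ exists on a compact set for the times in a segment $[0,s]\subset\C$, then on that set its time $s$ map is a uniform limit of elements of $\Gamma$.
\end{lemma}

\begin{proof}
We have $g_{a,c}\circ\iota^3(Z,Z')=(Z+aZ'^2+c,Z')$. By composing we obtain these shears for all $a,c\in\C$, so $\Gamma$ is a group. Conjugating by $\iota$, we see that $\Gamma$ contains the analogous shears in the second variable, and hence all translations. Commutators of translations with quadratic shears give the linear shears, so $\mathrm{SL}_2(\C)\subset\Gamma$.

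Let $\mathcal V$ be the set of polynomials $H$ for which there is a family $g_s\in\Gamma$, $s\in\C$, polynomial in all variables, with $g_s=\mathrm{id}+sV_H+O(s^2)$. Composing families shows that $\mathcal V$ is a vector space. Conjugating them shows that $H\circ g\in\mathcal V$ for $H\in\mathcal V$ and $g\in\Gamma$, since $g$ preserves $dZ\wedge dZ'$.

The quadratic shears give $Z'^3\in\mathcal V$. If $Z'^k\in\mathcal V$, then $(Z'+bZ^2)^k\in\mathcal V$ for all $b$. Taking the coefficient of $b^k$ gives $Z^{2k}\in\mathcal V$, and hence $Z'^{2k}\in\mathcal V$. So $\mathcal V$ contains arbitrarily high powers of $Z'$. Using translations and $\mathrm{SL}_2(\C)$, it contains all powers of all linear forms, and thus all polynomials.

Finally, the iterates $(g_{s/n})^n$ converge to the flow, by the convergence of Euler's method.
\end{proof}

\begin{proof}[Proof of Proposition \ref{push}]
After adding a small linear function to $H$ and rescaling, we may assume that $H(y)=1$, that $dH(y)\neq0$, and that $|H|<1$ on a compact neighborhood $K'$ of $K$.

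Take the irreducible component of $\{H=1\}$ through $y$, and remove the finitely many critical points of $H$ on it. What remains is a connected unbounded Riemann surface, to which $V_H$ is tangent without zeros. Hence a finite composition of flows of $V_H$, for complex times $s_1,\dots,s_k$, takes $y$ to a point of norm larger than $M$.

The field $V_{H^n/n}=H^{n-1}V_H$ equals $V_H$ on $\{H=1\}$ and tends uniformly to $0$ on $K'$. For large $n$ its flows for the times $s_1,\dots,s_k$ therefore have the same effect on $y$, and together move the points of $K$ by less than $1/2$. Now apply Lemma \ref{flow} to each of these flows.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Take $p$ in the dense set of Lemma \ref{family}. By Theorem \ref{renorm}(i), all the maps $f_\omega$ are as close as we like to the map associated with $p$ when $T_0$ is large. It therefore suffices to find, for each large $T_0$, one control $\omega$ for which $f_\omega$ has the properties in Theorem \ref{main}.

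Let $y_\omega=(x^*_{T_0},x^*_{T_0-1})$. This point depends continuously on $\omega$. There are no folds before $T_0$, so its backward orbit is given by the critical sequence. By Lemma \ref{local} this orbit converges to the saddle $(\xi_{\mathtt0},\xi_{\mathtt0})$. Thus $y_\omega$ lies on the unstable manifold of that saddle, and in particular in $K^-(f_\omega)$.

Consider the control $\omega^0=(2^{-j},0)_{j\geq0}$. The point $y_{\omega^0}$ has $Z_0=0$. Solving \eqref{normal} for $j=0$, as in Lemma \ref{return}, we see that it is captured up to $1$ and that $Z_1$ is negligible. Fix an open ball $B$ around $y_{\omega^0}$ such that, for $\omega^0$, all points of $\overline B$ are captured up to $1$ with $\|\Phi_1\|<1/20$. Put
\[
K_\omega=K^-(f_\omega)\cap\overline B .
\]
Any neighborhood of $K_\omega$ contains $K_{\omega'}$ for all $\omega'$ close to $\omega$.

\begin{definition}
A control $\omega$ is \emph{good} if $\sum|a_j|<\infty$, if $c_j=0$ for all large $j$, and if all points of $K_\omega$ are captured, with the maps $\Phi_j$ uniformly bounded on $K_\omega$.
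\end{definition}

Lemmas \ref{return} and \ref{idle}, with $M=1/10$, show that $\omega^0$ is good.

\begin{lemma}\label{limit}
Let $\omega$ be good. Then $K_\omega$ has a compact neighborhood $\mathcal U$ of captured points on which $\Phi_{4j}$ converges uniformly to a map $\Phi$. For every $y\in\mathcal U\setminus K^-(f_\omega)$ there is a polynomial $H$ with
\[
\max_{\Phi(K_\omega)}|H|<|H(\Phi(y))| .
\]
\end{lemma}

\begin{proof}
Choose $M$ with $\|\Phi_j\|<M-1$ on $K_\omega$ for all $j$, and then $j_0$ so large that Lemma \ref{idle} applies with $j_1=\infty$ and $S<1$. Let $\mathcal U$ be a compact neighborhood of $K_\omega$ that is captured up to $j_0$ with $\|\Phi_{j_0}\|<M-1$. By Lemmas \ref{return} and \ref{idle}, $\mathcal U$ is captured and $\|\Phi_j\|\leq M$ on it for $j\geq j_0$. Since $S\to0$ as $j_0\to\infty$, the sequence $\Phi_{4j}$ converges uniformly on $\mathcal U$.

For the same reason, if $j$ is a large multiple of $4$, the limit
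\[
\Theta=\lim_{k\to\infty}\tilde g_{4k-1}\circ\dots\circ\tilde g_j
\]
exists on the bidisk of radius $3M$ and is as close to the identity as we like. It is then injective on the bidisk of radius $5M/2$, and the image of that bidisk contains the bidisk of radius $2M$. On $\mathcal U$ we have $\Phi=\Theta\circ\Phi_j$, and hence $\chi_j\circ\Theta^{-1}\circ\Phi=\mathrm{id}$.

The backward iterates are uniformly bounded on $K_\omega$ and unbounded at $y$. So some coordinate $H_0$ of some $f_\omega^{-n}$ satisfies $\max_{K_\omega}|H_0|<|H_0(y)|$. The function $H_0\circ\chi_j\circ\Theta^{-1}$ is holomorphic on the bidisk of radius $2M$, and we take for $H$ one of its Taylor polynomials of high order.
\end{proof}

\begin{proposition}\label{key}
Let $\omega$ be good and let $U$ be an open set meeting $K_\omega$. Then there are good controls arbitrarily close to $\omega$ for which some point of $U$ is lost.
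\end{proposition}

\begin{proof}
Take $\mathcal U$ and $\Phi$ from Lemma \ref{limit}, with $\|\Phi\|\leq M$, and put $a=1/(8(M+2)^2)$. Since $K^-(f_\omega)$ has empty interior, we can choose $y\in U\cap\mathcal U$ outside it.

By Lemma \ref{limit} and Proposition \ref{push} there is $g\in\Gamma$ with $\|g\circ\Phi\|<M+1$ on $K_\omega$ and $\|g(\Phi(y))\|>36/a$. Replacing $g$ by $\iota\circ g$ if necessary, we may assume that $g(\Phi(y))=(Z,Z')$ satisfies
\begin{equation}\label{cone}
|Z'|<2|Z|,\qquad a|Z|>36 .
\end{equation}
These conditions are open, so we may also assume that
\[
g=g_{a^{(L)},c^{(L)}}\circ\dots\circ g_{a^{(1)},c^{(1)}}
\]
with all $a^{(i)}\neq0$. Let $\mathcal U'\subset\mathcal U$ be a compact neighborhood of $K_\omega$ on which $\|g\circ\Phi\|<M+1$.

For a large multiple $n$ of $4$, let $\omega(n)$ consist of the entries $0,\dots,n-1$ of $\omega$, followed by the $L$ pairs $(a^{(i)},c^{(i)})$, followed by $(a,0),(a/2,0),(a/4,0),\dots$. For large $n$ this is a control, and $\omega(n)\to\omega$. We indicate the control by a superscript.

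We claim that for large $n$ the set $\mathcal U$ is captured up to $n+L$ for $\omega(n)$, and that
\begin{equation}\label{conv}
\Phi_{n+L}^{\omega(n)}\longrightarrow g\circ\Phi\qquad\text{uniformly on }\mathcal U .
\end{equation}
Fix a large multiple $j$ of $4$. By continuity in the control, $\mathcal U$ is captured up to $j$ for $\omega(n)$ when $n$ is large, and $\Phi_j^{\omega(n)}\to\Phi_j^\omega$ uniformly on $\mathcal U$. Apply Lemma \ref{idle} to $\omega(n)$ between $j$ and $n$, with the bound $M+1$. It shows that $\mathcal U$ is captured up to $n$, and that $\|\Phi_n^{\omega(n)}-\Phi_j^{\omega(n)}\|$ is at most
\[
\sum_{i\geq j}\bigl(2(M+1)^2|a_i|+1/R_i\bigr),
\]
where the $a_i$ are the entries of $\omega$. This bound does not depend on $n$ and tends to $0$ as $j\to\infty$. Hence $\Phi_n^{\omega(n)}\to\Phi$ uniformly on $\mathcal U$. By Lemma \ref{return} and Theorem \ref{renorm}(ii), the next $L$ maps $\tilde g_n,\dots,\tilde g_{n+L-1}$ converge locally uniformly to the factors of $g$. This proves the claim.

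For large $n$ we have $K_{\omega(n)}\subset\mathcal U'$, so $\|\Phi_{n+L}^{\omega(n)}\|<M+1$ on $K_{\omega(n)}$. Lemma \ref{idle} applies from $n+L$ onwards with the bound $M+2$, because
\[
S=4a(M+2)^2+o(1)=\tfrac12+o(1).
\]
Therefore $\omega(n)$ is good. By \eqref{cone}, \eqref{conv} and Lemma \ref{escape}, the point $y$ is lost for $\omega(n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Enumerate the balls with rational center and radius as $U_1,U_2,\dots$, and let $2U_k$ be the concentric ball of twice the radius. Choose $n_0$ such that $y_\omega\in B$ for all $\omega$ in the set $\Omega_0$ of controls that share their first $n_0$ entries with $\omega^0$.

We construct good controls $\omega^k\in\Omega_{k-1}$ and integers $n_k>n_{k-1}$, and let $\Omega_k$ be the set of controls that share their first $n_k$ entries with $\omega^k$. We require that for every $\omega\in\Omega_k$:
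\begin{itemize}
\item[(a)] all points of $K_\omega$ are captured up to $k$;
\item[(b)] either $K_\omega\cap\overline{U_k}=\emptyset$, or $2U_k$ contains a lost point.
\end{itemize}
If $K_{\omega^{k-1}}$ misses $\overline{U_k}$, put $\omega^k=\omega^{k-1}$. Otherwise obtain $\omega^k$ from Proposition \ref{key} with $U=2U_k$. In both cases $\omega^k$ satisfies (a) and (b). These are open conditions on the control, so they hold on $\Omega_k$ for large $n_k$.

Let $\omega$ be the control contained in all the $\Omega_k$, and let $f=f_\omega$. By (a) every point of $K_\omega$ is captured. It therefore satisfies \eqref{tube} and lies in $K^+$. By (b) it is also a limit of lost points, whose orbits at some time are more than $\rho$ away from $(x_n^*)$. So the iterates of $f$ are not equicontinuous at any point of $K_\omega$. They are equicontinuous on the interior of $K^+$, and we conclude that
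\[
B\cap J^-\subset K_\omega\subset\partial K^+=J^+ .
\]
The set $B\cap J^-$ contains $y_\omega$, together with a disk around $y_\omega$ in the unstable manifold of $(\xi_{\mathtt0},\xi_{\mathtt0})$.

Finally, a periodic point in $B$ would belong to $K_\omega$ and so be captured. By \eqref{tube}, for $n\geq T_0$ its orbit would satisfy $|x_n|>1/3$ exactly at the times $n=T_j$. This is impossible, since $T_{j+1}-T_j\to\infty$. Hence $B$ contains no periodic points. As $J^\star$ is the closure of the saddle points, $B\cap J^\star=\emptyset$, and therefore
\[
\emptyset\neq B\cap J^-\subset J\setminus J^\star.\qedhere
\]
\end{proof}

\end{document}
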